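\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\newenvironment{pf}{\paragraph{{\sc Proof}}}{\qed\par\medskip}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\VV}{\mathbb V}
\newcommand{\bfI}{\mathbf I}
\newcommand{\hI}{\widehat{\mathbf I}}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\Y}{\mathcal Y}
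\newcommand{\fL}{\mathfrak L}
\newcommand{\fP}{\mathfrak P}
\newcommand{\one}{\mathbf 1}
\newcommand{\sh}[1]{\langle #1\rangle}
\newcommand{\wt}[1]{\widetilde{#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\HOM}{HOM}
\DeclareMathOperator{\END}{END}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Rep}{Rep}

\title[Quiver varieties and the affine Kac--Moody 2--category]
{Coherent sheaves on quiver varieties and the affine Kac--Moody 2--category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\g$ be a simply--laced simple Lie algebra of rank at least $3$. We identify the equivariant derived category of coherent sheaves on the Nakajima quiver varieties of $\g$, supported on the central fibre, with the homotopy category of a simple level zero representation of the Khovanov--Lauda--Rouquier $2$--category of $\widehat\g$. The indecomposable objects of this representation give Kashiwara's global basis of an extremal weight module, and the Rickard complexes of the coroot lattice are determinant line bundles. This categorifies Beck's isomorphism between the two presentations of the quantum loop algebra on these modules, and proves a conjecture of Gautam and Toledano Laredo.
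\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Let $\g$ be a complex, simple, simply--laced Lie algebra. Its quantum loop algebra has a Kac--Moody presentation and a loop presentation, and each comes with its own geometry. The first is governed by perverse sheaves on the representations of the affine quiver, and lifts to the $2$--category $\U$ of Khovanov--Lauda and Rouquier \cite{KL,Rou08}. The second was realised by Nakajima on the equivariant $K$--theory of the quiver varieties of $\g$ \cite{Nak01}.

Beck's isomorphism between the two presentations goes through the lattice operators of the affine braid group $B^a$ \cite{Beck}. Gautam and Toledano Laredo expressed these operators in terms of the Chari--Pressley series, and found that they act on $K$--theory by determinant line bundles \cite{GTL}. They conjectured that these line bundles, together with Rickard complexes, define an action of $B^a$ on the equivariant derived category.

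\subsection{}
In this paper we prove that conjecture, and show that it is part of an equivalence between the two geometries. The coherent category of the quiver varieties of $\g$ can be reconstructed from the $2$--category $\U$ of $\widehat\g$ alone. The model for such a statement is the equivalence between the constructible and coherent realisations of the affine Hecke algebra \cite{AB,Bez}.

\subsection{}
Let $\bfI$ and $\hI=\bfI\sqcup\{0\}$ be the finite and affine Dynkin diagrams. Fix a framing $W=(W_k)_{k\in\bfI}$ of dimension $\bw$, and set $\lambda=\sum\bw_k\varpi_k$. For $\mu=\lambda-\sum\bv_k\alpha_k$, let $\M_\mu=\M(\bv,\bw)$ be the corresponding quiver variety. It is acted upon by
\[G=G_\bw\times\C^\times,\qquad G_\bw=\textstyle\prod_k\GL(W_k)\]
Let $q$ be the standard character of $\C^\times$, and set $\sh1=q^{-1}[1]$.

Let $\D_\mu$ be the bounded derived category of $G$--equivariant coherent sheaves on $\M_\mu$ which are supported on the central fibre $\fL$, and set $\D=\bigoplus_\mu\D_\mu$. Since $\M_\lambda$ is a point, $\D_\lambda=D^b\Rep G$. We denote its unit object by $\OO$.

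For $i\in\bfI$, Cautis--Kamnitzer--Licata constructed kernels $\E_i,\F_i$ and invertible Rickard complexes $\Theta_i$ on these varieties \cite{CKL}. Let $C_k$ be the tautological complex \eqref{eq:C}.

\subsection{Lattice operators}\label{ss:lattice}
Let $T_i$ be the Coxeter generators of $B^a$, and $L_k$ the generators of its coroot lattice. Part (1) below is the conjecture of \cite{GTL}.

\begin{thm}\hfill
\begin{enumerate}
\item The assignment $T_i\mapsto\Theta_i$, $L_k\mapsto\det(C_k)^*$, where $i,k\in\bfI$, defines a homomorphism from $B^a$ to the group of isomorphism classes of invertible $G$--equivariant kernels on $\bigsqcup_\mu\M_\mu$.
\item If $\g$ has rank at least $3$, there are kernels $\E_0,\F_0$ such that $\{\E_i,\F_i\}_{i\in\hI}$ satisfy the Kac--Moody relations of the quantum loop algebra, as direct sum decompositions. Moreover, $T_0$ is mapped to the Rickard complex $\Theta_0$ of $\E_0,\F_0$.
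\end{enumerate}
\end{thm}

Thus, if $\sum n_k\alpha_k^\vee$ is dominant and $s_{i_1}\cdots s_{i_m}$ is a reduced expression of the corresponding translation, then
\[\Theta_{i_1}\cdots\Theta_{i_m}\cong\textstyle\bigotimes_k\det(C_k)^{-n_k}\]

\subsection{Main result}\label{ss:main}
A {\em word} is a product of the $\E_i,\F_i$, $i\in\hI$, and of their divided powers. Let $\PP\subset\D$ be the full subcategory of direct summands of finite sums of the objects $X\OO\sh n$, where $X$ is a word.

Regard $\lambda$ as a level zero weight of $\widehat\g$, and let $\U\one_\lambda$ be the category of $1$--morphisms of $\U$ with source $\lambda$. It has a unique maximal proper ideal which is stable under left composition. We denote the quotient by $\VV(\lambda)$. It is defined purely in terms of diagrams.

\begin{thm}
Assume that $\g$ has rank at least $3$.
\begin{enumerate}
\item The functors $\E_i,\F_i$, $i\in\hI$, extend to a $2$--representation of $\U$ on $\PP$.
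\item Evaluation on $\OO$ gives an equivalence $\VV(\lambda)\to\PP$, which extends to an equivalence of triangulated categories
\[K^b(\VV(\lambda))\stackrel{\sim}{\longrightarrow}\D\]
\item Up to shift, the indecomposable objects of $\PP$ are labelled by the global basis of the extremal weight module $V(\lambda)$. The object $M_b$ has class $b$, and
\[\sum_nv^n\dim\Hom(M_b,M_{b'}\sh n)=(b,b')\]
The objects $q^mM_b$ are the simple objects of a bounded $t$--structure on $\D$.
\end{enumerate}
\end{thm}

\subsection{Remarks}
\begin{enumerate}
\item The quantum parameter is $v=[\sh{-1}]=-q$. With this choice, the class of $\Theta_i$ is the quantum Weyl group operator, and no bipartite sign is needed.
\item The proof uses the fact that any three nodes of $\hI$ can be conjugated into $\bfI$. It therefore does not cover $\mathfrak{sl}_2$ and $\mathfrak{sl}_3$.
\item The $2$--morphisms in (1) are natural transformations of functors on $\PP$. We construct them as morphisms of kernels only for a large framing.
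\end{enumerate}

\subsection{Comparison with earlier work}
On the level of Grothendieck groups, Nakajima identified $K(\D)$ with $V(\lambda)$ \cite{Nak04}. The canonical basis of $K(\D)$ was predicted by Lusztig \cite{Lus} and constructed by Varagnolo--Vasserot \cite{VV03}. For Springer fibres, hence for quiver varieties of type $\mathsf A$, its categorical meaning was found by Bezrukavnikov--Mirkovi\'c \cite{BM}.

Cautis--Kamnitzer--Licata categorified the action of the finite quantum group, and obtained an affine braid group action on the non--equivariant derived category \cite{CKL}. Their results are the starting point of this paper. Level zero actions in type $\mathsf A$ appear in \cite{CK18}. For $\mathfrak{sl}_2$, Shan--Varagnolo--Vasserot matched quiver Hecke modules with coherent sheaves for one half of the quantum loop algebra \cite{SVV}.

The category $\VV(\lambda)$ is a cell $2$--representation in the spirit of \cite{MM}. The idea of deriving the quiver Hecke relations from deformation classes and dimension counts is due to Cautis \cite{Cau14}. His theorem gives these relations modulo certain ``transient'' maps, and under restrictions on the weights, so we do not use it directly.

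\subsection{Idea of the proof of Theorem \ref{ss:main}}
The kernel $\E_0$ is defined by conjugating a finite generator, as in Beck's formula. The proof then has three steps.

The first is purity: there are no extensions between objects of $\PP$. By adjunction, this is a statement about $\D_\lambda$. In the {\em split} Grothendieck group, the classes of words in that weight are polynomials in the coefficients of the Chari--Pressley series. It therefore suffices to compute these coefficients, and they turn out to be the exterior powers of the $W_k$.

The second step is the quiver Hecke relations. They are forced up to a $3$--cocycle on a cubical complex of weights. This complex may be complicated for a given $\bw$. For a large framing, however, it contains a thick convex tube on which the cocycle is trivial.

The third step transfers the relations from a large framing to $\bw$, by adding a projective module over the preprojective algebra to every point of $\M_\mu$.

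\subsection{Outline of the paper}
Section \ref{se:background} states the results that we quote. Theorem \ref{ss:lattice} is proved in Section \ref{se:lattice}. The three steps above occupy Sections \ref{se:purity}, \ref{se:KLR} and \ref{se:descent}, and the proof is completed in Section \ref{se:end}.

\section{Background and notations}\label{se:background}

\subsection{Braid groups}
We identify roots with coroots. Let $\theta$ be the highest root, $h$ the Coxeter number and $V_\lambda$ the irreducible $\g$--module of highest weight $\lambda$. Set $\bar\alpha_0=-\theta$, $\bar\alpha_i=\alpha_i$ for $i\in\bfI$, and $\mu_i=(\mu,\bar\alpha_i)$. For distinct nodes, we write $i\sim j$ if they are adjacent, and $i\perp j$ otherwise.

The extended affine braid group $B^e$ is generated by the finite braid group and a copy $\{Y^\nu\}$ of the weight lattice, subject to
\begin{equation}\label{eq:Bernstein}
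T_iY^\nu=Y^\nu T_i\quad\text{if }\nu_i=0,
\qquad
T_i^{-1}Y^\nu T_i^{-1}=Y^{s_i\nu}\quad\text{if }\nu_i=1
\end{equation}
for $i\in\bfI$. It suffices to impose these for $Y_k=Y^{\varpi_k}$. The subgroup $B^a$ is generated by the $T_i$ and the $L_k=Y^{\alpha_k}$.

\subsection{Extremal weight modules}\label{ss:extremal}
Let $U$ be the quantum loop algebra over $\Q(v)$, with Chevalley generators $E_i,F_i$, $i\in\hI$. The group $B^e$ acts on $U$, and $T_i$ is implemented by the quantum Weyl group operator $\mathbb S_i$. On a highest weight vector $m$ of weight $n$ for the node $i$,
\begin{equation}\label{eq:S}
\mathbb S_iF_i^{(r)}m=(-1)^{n-r}v^{(n-r)(r+1)}F_i^{(n-r)}m
\end{equation}
Let $V(\lambda)$ be the extremal weight module, with generator $u_\lambda$. We use the following facts \cite{Kas94,Kas02,CP01,Nak04,BN}.
\begin{itemize}
\item[(E1)] A $U$--module generated by a vector of weight $\lambda$, whose weights are among those of $V_\lambda$, is a quotient of $V(\lambda)$.
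\item[(E2)] The weight zero subalgebra of $U$ identifies $V(\lambda)_\lambda$ with the ring $\Q(v)\otimes R(G_\bw)$. The global basis corresponds to the irreducible characters, and the $\delta$--grading to the degree. The $r$th coefficient $P_{k,r}$ of the Chari--Pressley series corresponds to $c^r\bigwedge^rW_k$, where $c=\pm v^m$ does not depend on $r$.
\item[(E3)] There is a unique bilinear form on $V(\lambda)$ such that $(u_\lambda,-)$ is the coefficient of the trivial character, and $E_i$ is adjoint to $v^{-1}K_i^{-1}F_i$. It is symmetric, and the global basis satisfies $(b,b')\in\delta_{bb'}+v\Z[v]$.
\item[(E4)] Every global basis element is obtained by applying a canonical basis element of $U^+$ to an extremal vector, which is itself obtained from $u_\lambda$ by applying divided powers.
\end{itemize}
Regarding (E4), these vectors are basis elements or zero by \cite[\S8.2]{Kas94}, and their span is stable under all $E_i,F_i$. We also need the straightening identity \cite[Prop.~3.5]{CP91}, \cite[Prop.~5.2]{GTL}, in the form
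\begin{equation}\label{eq:straight}
E_k^{(r)}\,(Y_kT_k^{-1}E_k)^{(r)}\,u_\lambda=c^rP_{k,r}\,u_\lambda
\end{equation}
for another constant $c=\pm v^m$.

\subsection{The $2$--category}\label{ss:U}
Orient the affine diagram. An action of the quiver Hecke algebra consists of dots $x_i\in\End^2(\E_i)$ and crossings $\tau:\E_i\E_j\to\E_j\E_i$ of degree $-a_{ij}$, subject to the relations below. A numerical subscript denotes a position in a word, counted from the left.
\begin{itemize}
\item[(H1)] Dots slide through a crossing of distinct colours. On $\E_i\E_i$, we have $\tau x_2-x_1\tau=1=x_2\tau-\tau x_1$.
\item[(H2)] $\tau^2=0$ on $\E_i\E_i$, and $\tau^2=Q_{ij}$ on $\E_i\E_j$ and $\E_j\E_i$ for $i\neq j$. Here $Q_{ij}=1$ if $i\perp j$, and $Q_{ij}=Q_{ji}=x_i-x_j$ if $i\to j$.
\item[(H3)] $\tau_1\tau_2\tau_1=\tau_2\tau_1\tau_2$ on $\E_i\E_j\E_k$, unless $i=k\sim j$. In that case the difference is the sign $\epsilon$ for which $\epsilon\tau_1\tau_2\tau_1$ is idempotent.
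\end{itemize}
Let $\U$ be the corresponding graded, idempotent complete $2$--category over $\C$.
\begin{itemize}
\item[(U1)] The graded pieces of its Hom spaces are finite--dimensional, $\End^0(\one_\mu)$ is spanned by the identity, and the relations of $U$ hold in its split Grothendieck group \cite{KL}.
\item[(U2)] Every canonical basis element of $U^+$ is the class of a $1$--morphism \cite{VV11,Rou12}.
\item[(U3)] Consider a graded, idempotent complete $2$--category with finite--dimensional Hom spaces, in which $\END(\one_\mu)$ is non--negatively graded with scalars in degree $0$. Integrable $1$--morphisms $\E_i,\F_i$ satisfying (K1)--(K3) below and (H1)--(H3) extend to an action of $\U$ \cite[Thm.~1.1]{CL}.
\end{itemize}
By (U1), a sum of proper stable ideals of $\U\one_\lambda$ cannot contain the identity of $\one_\lambda$. This gives the maximal ideal used in \ref{ss:main}.

\subsection{Quiver varieties}\label{ss:quiver}
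We follow \cite{Nak98,Nak01}. A point of $\M_\mu$ is a solution $(B,\imath,\jmath)$ of the moment map equation such that $\ker\jmath$ contains no non--zero $B$--stable subspace. The group $\C^\times$ scales all three maps. Let $\V_k$ be the tautological bundles, set $\wt\V_k=W_k\oplus\bigoplus_{l\sim k}\V_l$, and consider the complex in degrees $-1,0,1$
\begin{equation}\label{eq:C}
C_k:\quad q^{-2}\V_k\stackrel{\sigma_k}{\longrightarrow}q^{-1}\wt\V_k\stackrel{\varrho_k}{\longrightarrow}\V_k
\end{equation}

The variety $\M_\mu$ is non--empty exactly when $\mu$ is a weight of $V_\lambda$. It is then smooth, connected and symplectic, of dimension $(\lambda,\lambda)-(\mu,\mu)$, and is proper over an affine cone. On the central fibre $\fL$, we have $\imath=0$ and $B$ is nilpotent. The fibre product of $\M_\mu$ and $\M_\nu$ over the cone has dimension at most $\frac12(\dim\M_\mu+\dim\M_\nu)$. If $\mu_i\geq0$, the locus where $\varrho_i$ has corank $s$ has codimension $s(s+\mu_i)$. The group $K(\D)$ is free over $R(G)$.

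A {\em kernel} is a bounded equivariant complex of coherent sheaves on $\M_\mu\times\M_\nu$ supported on the above fibre product. We denote convolution by juxtaposition. Set $\Hom^n(X,Y)=\Hom(X,Y\sh n)$ and $\HOM=\bigoplus_n\Hom^n$. Each $\Hom^n$ is finite--dimensional, so kernels and objects of $\D$ have the Krull--Schmidt property.

\subsection{Hecke kernels}\label{ss:Hecke}
Let $\fP_i^{(r)}$ be the variety of pairs $V\subset V'$ whose quotient has dimension $r$ and is concentrated at $i\in\bfI$. It is smooth, connected and Lagrangian. The kernels $\E_i^{(r)},\F_i^{(r)}$ of \cite{CKL} are line bundles on it. The second one has the form $q^n\det(\V_i'/\V_i)^m$. Here $m$ depends only on $\mu_i$ and $r$, and $n$ is the sum of a function of $r$ and of $r$ times a linear function of $(\bv,\bw)$. By \cite{CKL,CKL10}, the following hold.
\begin{itemize}
\item[(K1)] The right and left adjoints of $\E_i\one_\mu$ are $\F_i\sh{\mu_i+1}$ and $\F_i\sh{-\mu_i-1}$.
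\item[(K2)] $\E_i\F_i\one_\mu\cong\F_i\E_i\one_\mu\oplus[\mu_i]\one_\mu$ if $\mu_i\geq0$, and symmetrically if $\mu_i\leq0$. Here $[n]X=X\sh{n-1}\oplus X\sh{n-3}\oplus\cdots\oplus X\sh{1-n}$.
\item[(K3)] $\E_i\F_j\cong\F_j\E_i$ for $i\neq j$.
\item[(K4)] $\E_i^r\cong[r]!\,\E_i^{(r)}$, $\E_i\E_j\cong\E_j\E_i$ if $i\perp j$, and $\E_i\E_j\E_i\cong\E_j\E_i^{(2)}\oplus\E_i^{(2)}\E_j$ if $i\sim j$.
\end{itemize}
Only $\C^\times$ is recorded in {\em loc.\ cit.} To include $G_\bw$, we give $\F_i$ its natural equivariant structure, and define that of the other kernels by (K1) and (K4). The isomorphisms (K3) are identities between tautological line bundles. Those in (K2), and the splitting of $\E_i^r$, are built from adjunctions and the invariant classes of \ref{ss:deform}. They are therefore equivariant. The remaining relations follow from these in the split Grothendieck group, by integrability.

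\subsection{Rickard complexes}\label{ss:Rickard}
The Rickard complex \cite{CR,CKL13} has terms $A_s\sh{-s}$ in homological degree $s\geq0$, where
\[A_s=\F_i^{(\mu_i+s)}\E_i^{(s)}\one_\mu\quad\text{if }\mu_i\geq0,
\qquad
A_s=\E_i^{(s-\mu_i)}\F_i^{(s)}\one_\mu\quad\text{if }\mu_i\leq0\]
We let $\Theta_i\one_\mu$ be its convolution, tensored with $q^{\max(\mu_i,0)}$. It is invertible, and its class is $\mathbb S_i$. Set
\[\Y_k=\det(q^{-1}\V_k),\qquad
\LL_k=\det(C_k)^*=\det(q^{-1}W_k)^{-1}\textstyle\bigotimes_l\Y_l^{a_{kl}}\]
\begin{itemize}
\item[(R1)] The differential spans the space of maps between two consecutive non--zero terms, and a complex with these terms has at most one convolution \cite{CKL13}.
\item[(R2)] The non--zero $A_s$ are pure sheaves, supported on distinct irreducible components of the fibre product \cite[\S3]{Cau12}, \cite[\S7]{CKL}.
\item[(R3)] After forgetting equivariance, the $\Theta_i$ satisfy the braid relations, and
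\begin{gather*}
\Theta_j\E_i\cong\E_i\Theta_j\quad(i\perp j),\qquad
\Theta_i\Theta_j\E_i\cong\E_j\Theta_i\Theta_j\quad(i\sim j),\\
\Theta_i\Y_j\cong\Y_j\Theta_i\quad(i\neq j),\qquad
\Theta_i\Y_i\LL_i^{-1}\Theta_i\cong\Y_i
\end{gather*}
See \cite[\S5]{CK12} and \cite[\S5]{Cau15} for the first line, and \cite[Thm.~7.3]{CKL} for the second.
\end{itemize}

\subsection{Deformations}\label{ss:deform}
Setting the $k$th moment map equal to $\alpha_k(\zeta)$ deforms $\M_\mu$ over $\zeta\in\h$. The Kodaira--Spencer classes give elements $\kappa_\zeta\in\End^2(\one_\mu)$, which are linear in $\zeta$. If a kernel $X$ deforms in the direction $(\zeta,\zeta')$, then $\kappa_{\zeta'}X=X\kappa_\zeta$ \cite{HT}. The deformation axioms of a geometric categorical action \cite{CK12}, which are verified in \cite{CKL}, give the following.
\begin{itemize}
\item[(D1)] $\kappa_\zeta\E_i=\E_i\kappa_\zeta$ if $\bar\alpha_i(\zeta)=0$.
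\item[(D2)] If $\bar\alpha_i(\zeta)\neq0$, the endomorphism $\E_i\kappa_\zeta\E_i$ of $\E_i^{(2)}\sh{-1}\oplus\E_i^{(2)}\sh1$ has an invertible component from the second summand to the first.
\item[(D3)] If $i\sim j$ and $(\bar\alpha_i+\bar\alpha_j)(\zeta)=0$, then $\kappa_\zeta$ commutes with the cone of a non--zero map $\E_i\E_j\sh{-1}\to\E_j\E_i$.
\end{itemize}

\section{Lattice operators}\label{se:lattice}

\subsection{Equivariance}\label{ss:equiv}
\begin{lem}
The isomorphisms (R3) hold $G$--equivariantly.
\end{lem}
\begin{pf}
Let $X,Y$ be the two sides of one of them. The non--equivariant endomorphisms of $X$ are the functions on some $\M_\mu$ or $\fP_i^{(1)}$. These form a non--negatively graded ring with $\C$ in degree $0$. The non--equivariant maps $X\to Y$ form a free graded module of rank one over it, whose lowest piece is a $G$--stable line. Thus $X\cong\chi\otimes Y$ for a character $\chi$ of $G$.

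For the relations which do not involve the $\Y_k$, both sides induce the same operator on $K(\D)$, by the corresponding identity for the $\mathbb S_i$. This operator is non--zero on the copy of $V_\lambda$ generated by $[\OO]$. Since $K(\D)$ is free over $R(G)$, we get $\chi=1$.

For the others, let $n=\mu_i\geq0$ and restrict to the open subset of $\M_\mu$ where $\varrho_i$ is onto. Setting $q^{-2}\V_i'=\ker\varrho_i$ identifies it with an open subset of $\M_{s_i\mu}$. There, $\Theta_i\one_\mu=q^n\F_i^{(n)}$ and $\Theta_i\one_{s_i\mu}=\E_i^{(n)}$ are line bundles on the graph of this identification, and their product is $q^n$. They clearly commute with $\Y_j$ for $j\neq i$. Denoting objects on $\M_{s_i\mu}$ by a prime, we have $\det C_i=\det(q^{-2}\V_i'/\V_i)$ and $\det C_i'=\det(\V_i'/\V_i)^{-1}$. Hence
\[\Y_i'\LL_i'^{-1}=q^{-n}\Y_i,\qquad\Y_i\LL_i^{-1}=q^{-n}\Y_i'\]
and $\chi=1$ in both weights.
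\end{pf}

\subsection{Proof of Theorem \ref{ss:lattice}, (1)}
On a finite cover of $G$, choose characters $\chi_l$ such that $\prod_l\chi_l^{a_{kl}}=\det(q^{-1}W_k)^{-1}$. By Lemma \ref{ss:equiv}, the assignment $T_i\mapsto\Theta_i$, $Y_k\mapsto\chi_k\Y_k$ satisfies the relations of $B^e$, and maps $L_k$ to $\LL_k$. The images of the generators of $B^a$ are $G$--equivariant, so the isomorphisms between their products are too.\qed

\medskip
The $\chi_k$ cancel under conjugation. Hence $B^e$ acts on isomorphism classes of $G$--equivariant kernels, and we denote this action by $\Ad$. Clearly $\Ad(Y^\nu)\E_k\cong\E_k$ if $\nu_k=0$. As for quantum groups, the first line of (R3) implies that
\begin{equation}\label{eq:simple}
\Ad(T_u)\E_k\cong\E_l\qquad\text{if }u\alpha_k=\alpha_l
\end{equation}
for $u$ in the finite Weyl group. From now on, $\g$ has rank at least $3$.

\subsection{The affine node}\label{ss:E0}
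\begin{lem}
The kernel $\E_0=\Ad(T_uY_k^{-1})\E_k$ does not depend on the choice of $k\in\bfI$ and of $u$ in the finite Weyl group such that $u\alpha_k=-\theta$.
\end{lem}
\begin{pf}
The pairs $(u,k)$ label the chambers of the arrangement induced on the hyperplane $\theta^\perp$. Two adjacent chambers are related by one of the following moves.

The first replaces $(u,k)$ by $(us_j,k)$, where $j\perp k$. It does not change $\E_0$, since $T_j$ commutes with $Y_k$ and fixes $\E_k$.

The second replaces $(u,k)$ by $(us_js_k,j)$, where $j\sim k$. Since $(u\alpha_j,\theta)=1$, the root $u\alpha_j$ is positive, while $us_j\alpha_k=u\alpha_j-\theta$ is negative. Thus $T_{us_js_k}=T_uT_jT_k^{-1}$. Set $\eta=\varpi_k-\varpi_j$. Then $s_k\eta$ pairs to $0$ with $\alpha_j$ and to $-1$ with $\alpha_k$. By \eqref{eq:Bernstein},
\[\Ad(T_jT_k^{-1}Y_j^{-1})\E_j\cong\Ad(T_jT_k^{-1}Y^\eta)\E_j\cong\Ad(Y^{s_k\eta}T_jT_k)\E_j\cong\Ad(Y_k^{-1})\E_k\]
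as required.
\end{pf}

We define $\E_0^{(r)},\F_0^{(r)}$ and $\Theta_0$ by the same conjugation. Thus $\Theta_0$ is the Rickard complex of $\E_0,\F_0$. Write $u=u's_k$, so that $u'\alpha_k=\theta$. By \eqref{eq:Bernstein}, $T_kY_k^{-1}=Y_kT_k^{-1}\prod_{j\sim k}Y_j^{-1}$, and therefore
\begin{equation}\label{eq:E0}
\E_0\cong\Ad(T_{u'}Y_kT_k^{-1})\E_k
\end{equation}
The element $t_{\varpi_k}s_k$ of the extended affine Weyl group lifts to $Y_kT_k^{-1}$, and is minimal in its coset for the finite Weyl group. Hence $T_{u'}Y_kT_k^{-1}=T_y$, where $y=u't_{\varpi_k}s_k$ maps $\alpha_k$ to $\alpha_0$. It follows that $T_yT_kT_y^{-1}=T_0$ in $B^e$, and that $T_yE_k=E_0$ in $U$. In particular, $\Theta_0$ is the image of $T_0$.

\subsection{Reduction to the finite diagram}\label{ss:reduction}
\begin{prop}
Let $J\subset\hI$ have at most three elements. There are $b\in B^e$ and an embedding of diagrams $j\mapsto j'$ of $J$ into $\bfI$ such that, for $j\in J$, the kernels $\E_j^{(r)},\F_j^{(r)}$ are the images of $\E_{j'}^{(r)},\F_{j'}^{(r)}$ under $\Ad(b)$, and $b$ maps $\alpha_{j'}$ to $\bar\alpha_j$.
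\end{prop}
\begin{pf}
We may assume that $0\in J$. The roots $\bar\alpha_j$, $j\in J$, are linearly independent. A simply--laced root system of rank at most $3$ has no proper subsystem of the same rank, so they form a base of the roots in their span. There is therefore an element $u$ of the finite Weyl group, and there are nodes $j'\in\bfI$, such that $u\alpha_{j'}=\bar\alpha_j$. Take $b=T_uY_{0'}^{-1}$. The claim for the $\E_j$ follows from Lemma \ref{ss:E0} and \eqref{eq:simple}. It extends to the other kernels by (K1), (K4) and the Krull--Schmidt property.
\end{pf}

Each of the relations (K1)--(K4) involves at most two nodes. They therefore hold on $\hI$, which proves Theorem \ref{ss:lattice} (2).

\subsection{Deformation classes}\label{ss:kappa}
\begin{lem}
For $i\in\bfI$, we have $\kappa_{s_i\zeta}\Theta_i=\Theta_i\kappa_\zeta$. Consequently, (D1)--(D3) hold on $\hI$.
\end{lem}
\begin{pf}
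We treat $\mu_i\geq0$, the other case being symmetric. The difference of the two sides is $\Theta_i\phi$, for a class $\phi$ in
\[HH^2(\M_\mu)=H^0(\M_\mu,\textstyle\bigwedge^2T)\oplus H^1(\M_\mu,T)\]
Here we used that $H^2(\M_\mu,\OO_{\M_\mu})=0$. It therefore suffices to show that $\phi$ vanishes on an open set whose complement has codimension at least $2$.

Consider the reflection correspondence $\wt Z$ between the deformations of $\M_\mu$ and $\M_{s_i\mu}$ \cite{Lus2}. It consists of the pairs of points with parameters $\zeta,s_i\zeta$ which agree away from $i$, and whose endomorphisms $\sigma_i\varrho_i$ of $\wt\V_i$ differ by the scalar $\alpha_i(\zeta)$. Let $Z$ be its fibre over $\zeta=0$. Both $\Theta_i$ and its inverse are supported on $Z$, and the rank of $\sigma_i\varrho_i$ is the same on both sides of $Z$. We may therefore restrict these kernels to open sets defined by that rank.

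If $\mu_i>0$, take the locus where $\varrho_i$ is onto. Over it, $\wt Z$ is the graph of an isomorphism, and $\Theta_i$ is a tautological line bundle on $Z$.

If $\mu_i=0$, take the locus where $\varrho_i$ has corank at most $1$. The corank $1$ locus is a divisor $D$, which is a $\mathbb P^1$--bundle over a base $B$. Here $\wt Z$ is the fibre product of a family of Atiyah flops. It is a flat family of local complete intersections, and $Z$ is the union of the diagonal $\Delta$ and $D\times_BD$. The kernel $\Theta_i$ is the spherical twist: it is the extension of a line bundle on $D\times_BD$ by $\OO_\Delta$ given by the counit. It is therefore a line bundle on $Z$ which restricts to $\OO_\Delta(D)$ on $\Delta$. The same is true of the dualising sheaf $\omega_Z$, so the two differ by a power of $\det\V_i\boxtimes\det\V_i^{-1}$. Compare \cite[\S4]{Cau12}.

In both cases $\Theta_i$ extends to a line bundle on $\wt Z$ over the chosen open set, so $\phi$ vanishes there. Finally, the $\Y_k$ extend to the deformation, and thus commute with $\kappa_\zeta$. The last statement now follows from Proposition \ref{ss:reduction}.
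\end{pf}

\section{Purity}\label{se:purity}

\subsection{The Chari--Pressley coefficients}\label{ss:CP}
Fix $k\in\bfI$, and set $n=\bw_k$ and $\G^{(r)}=\Ad(Y_kT_k^{-1})\E_k^{(r)}$.

\begin{lem}
For $0\leq r\leq n$, we have $\E_k^{(r)}\G^{(r)}\OO\cong\bigwedge^r(qW_k)$.
\end{lem}
\begin{pf}
The variety $\M_{\lambda-r\alpha_k}$ is $T^*\Gr$, where $\Gr$ is the Grassmannian of $r$--planes $\V_k\subset qW_k$. Let $d=r(n-r)$ be the dimension of $\Gr$. The object $S_r=\F_k^{(r)}\OO$ is a line bundle on the zero section, whose normal bundle is $q^2\Omega^1$. Hence $\Ext^*(S_r,S_r)=H^*(\Gr)$, and this space coincides with $\END(S_r)$. We claim that
\begin{equation}\label{eq:ThetaS}
\Theta_kS_r\cong q^{n-r}S_{n-r}\sh{-d}
\end{equation}
The Rickard complex presents $\Theta_kS_r$ as a bounded complex of sums of shifts of $S_{n-r}$, that is of graded free modules over the local ring $H^*(\Gr)$. Since $\Theta_k$ is an equivalence, this complex is indecomposable and has no self--extensions. Its minimal model is therefore a single free module of rank one, whose class is given by \eqref{eq:S}. The term of the Rickard complex which involves $\F_k^{(n-r-j)}$ contributes powers of $v$ with exponent at most $(n-r)(r+1)-j-j^2$. The surviving module thus comes from $j=0$, which proves \eqref{eq:ThetaS}.

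Since $\Theta_k\OO=q^nS_n$ and $\E_k^{(r)}S_n=S_{n-r}$, we get
\[\G^{(r)}\OO\cong q^n\Y_k\Theta_k^{-1}S_{n-r}\cong\det\V_k\otimes S_r\sh d\]
By Bott's theorem, $H^p(\Gr,\Omega^{p'}\otimes\det\V_k^*)$ vanishes unless $p=p'=0$ \cite{Snow}. Thus $R\Hom(S_r,\det\V_k^*\otimes S_r)=\bigwedge^r(qW_k)^*$. The Serre functor of $T^*\Gr$ is $\sh{2d}$, so
\[R\Hom(S_r,\det\V_k\otimes S_r)\cong\textstyle\bigwedge^r(qW_k)\sh{-2d}\]
The result follows since $\E_k^{(r)}=R\Hom(S_r,-)\sh d$.
\end{pf}

\subsection{Vanishing of extensions}\label{ss:pure}
Let $\Lambda$ be the {\em split} Grothendieck group of $\D$, tensored with $\Q(v)$, where $v=\sh{-1}$. It has a basis given by the indecomposable objects up to the shift $\sh1$. By Theorem \ref{ss:lattice} it is a $U$--module, and (E1) gives a map $f:V(\lambda)\to\Lambda$ with $f(u_\lambda)=[\OO]$. Set $\wt W_k=q^{h-1}W_k$ and
\[\langle M,M'\rangle=\textstyle\sum_nv^n\dim\Hom^n(M,M')\]

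\begin{prop}\hfill
\begin{enumerate}
\item If $X$ is a word of weight $d\delta$, then $X\OO$ is a direct sum of objects $V\sh n$, where $V$ is an irreducible representation of $\prod_k\GL(\wt W_k)$ of degree $d$. Every irreducible representation occurs for some $X$.
\item $\Hom(M,M'[m])=0$ for $M,M'\in\PP$ and $m\neq0$.
\item $\langle f(x),f(y)\rangle=(\bar x,y)$. In particular, $f$ is injective.
\item A non--zero ideal of $\PP$ which is stable under all words contains the identity of $\OO$.
\end{enumerate}
\end{prop}
\begin{pf}
Choose $u'$ with $u'\alpha_k=\theta$, and let $\beta_1,\ldots,\beta_l$ be its inversions. None of them is $\alpha_k$, so $\lambda-r\alpha_k+\beta_p$ is not a weight of $V_\lambda$. On the weight $\lambda-r\alpha_k$, each factor $\Theta_j$ of $T_{u'}$ therefore reduces to a single term $q^m\F_j^{(m)}$, with inverse $q^{-m}\E_j^{(m)}$. The sum of the exponents is
\[(\lambda-r\alpha_k,\textstyle\sum\beta_p)=(\lambda,\textstyle\sum\beta_p)+r(h-2)\]
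because $\sum\beta_p=\rho-u'^{-1}\rho$. By \eqref{eq:E0} and Lemma \ref{ss:CP}, there is thus a word $X_{k,r}$ of weight $r\delta$ such that
\[X_{k,r}\OO\cong q^{r(h-2)}\E_k^{(r)}\G^{(r)}\OO\cong\textstyle\bigwedge^r\wt W_k\]
The same computation in $V(\lambda)$, together with \eqref{eq:straight}, shows that $X_{k,r}u_\lambda=c^rP_{k,r}u_\lambda$, where $c=\pm v^m$ does not depend on $r$.

A word which preserves $\D_\lambda$ acts on it by tensoring with its value on $\OO$. Hence $f$ restricts to a ring homomorphism $V(\lambda)_\lambda\to\Lambda_\lambda$. By (E2), it maps each irreducible character to $\pm v^m$ times the class of the corresponding representation of $\prod\GL(\wt W_k)$. The class of $X\OO$ lies in the image of $f$, and there is no cancellation in a split Grothendieck group. This proves (1).

For (2), adjunction reduces us to $M=\OO$, and (1) applies. Both sides of (3) have the same adjunction properties, by (K1) and (E3). They agree for $x=u_\lambda$, by the above description of $f$.

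For (4), take a non--zero map $X\OO\to M'$ in the ideal. Its adjoint $\OO\to X^*M'$ is non--zero and lies in the ideal, and it splits by (1).
\end{pf}

By (1), $\PP$ is graded by the affine weights of words.

\subsection{Generation}\label{ss:gen}
\begin{prop}
The inclusion of $\PP$ extends to an equivalence $K^b(\PP)\to\D$.
\end{prop}
\begin{pf}
By Proposition \ref{ss:pure} (2), it extends to a fully faithful functor. Its image $\D'$ is thick, since $\PP$ is idempotent complete. It contains $\D_\lambda$, and is stable under $q$ and under all words. It is therefore stable under the $\Theta_i^{\pm1}$ for $i\in\hI$, and hence under the $\LL_j^{\pm1}$.

By \cite{Nee}, it suffices to show that an equivariant quasi--coherent complex $M$ supported on $\fL$ which is right orthogonal to $\D'$ is zero. Let $\mu<\lambda$ be its weight, and argue by descending induction. For $i\in\bfI$, choose $j\sim i$ in $\bfI$. By adjunction and induction, $\E_i\LL_j^rM=0$ for all $r\in\Z$. The map $\fP_i^{(1)}\to\M_{\mu+\alpha_i}$ is projective, and $\LL_j$ is relatively ample for it. Hence $M$ pulls back to zero on $\fP_i^{(1)}$. Its derived fibre thus vanishes wherever $\varrho_i$ is not onto. Since $B$ is nilpotent and $\imath=0$ on $\fL$, these loci cover $\fL$ as $i$ varies. Therefore $M=0$.
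\end{pf}

\subsection{Large framings}\label{ss:large}
For $N\geq0$, set $\bw'_k=\bw_k+2N$ and $\lambda'=\lambda+2N\rho$.

\begin{lem}
Let $X$ be a word, and let $\mu$ be congruent to $\lambda$ modulo the root lattice. For $N\gg0$, the kernel $X\one_\mu$ for the framing $\bw'$ is non--zero.
\end{lem}
\begin{pf}
Suppose that it is zero. By Proposition \ref{ss:pure} (3), $X$ kills $V(\lambda')_\mu$. For generic spectral parameters, the tensor product of $\bw_k'$ copies of each fundamental module is irreducible, and is a quotient of $V(\lambda')$ by (E1). Hence $X$ kills its $\mu$--weight space for all spectral parameters.

Specialising to $v=1$, we find that $X$ kills the $\mu$--weight space of $\bigotimes V_{\varpi_k}^{\otimes\bw_k'}$, on which $E_0,F_0$ act as root vectors for $\mp\theta$. This $\g$--module contains $V_\lambda\otimes(\C\oplus\g)^{\otimes N}$. For large $N$, it therefore contains any given irreducible module having $\mu$ as a weight. However, a monomial in root vectors is non--zero in $\dot U(\g)\one_\mu$ by the PBW theorem, so it acts non--trivially on one of these modules.
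\end{pf}

\section{Quiver Hecke relations}\label{se:KLR}

\subsection{}\label{ss:KLR}
\begin{prop}
Let $\Omega\subset\h^*_{\mathbb R}$ be a ball. For $N\gg0$, there are morphisms of kernels $x_i,\tau$ for the framing $\bw'$ which satisfy (H1)--(H3) on all affine weights whose finite part lies in $\Omega$.
\end{prop}

The proof occupies this section. It only involves weights whose finite part lies within a bounded distance of $\Omega$. By Lemma \ref{ss:large}, we may assume that all words of length at most $4$ are non--zero on these weights. The normalisation of $\tau$ is allowed to depend on the affine weight, and not only on its finite part.

\subsection{Degree bounds}\label{ss:bounds}
\begin{lem}\hfill
\begin{enumerate}
\item If $X$ is a product of at most three divided powers attached to distinct nodes, then $\End^n(X)=0$ for $n<0$.
\item If $i,j,k$ are distinct, the following spaces are one--dimensional:
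\[\Hom^{-a_{ij}}(\E_i\E_j,\E_j\E_i),\qquad
\Hom^{-a_{ij}-a_{ik}-a_{jk}}(\E_i\E_j\E_k,\E_k\E_j\E_i)\]
\end{enumerate}
\end{lem}
\begin{pf}
(1) By Proposition \ref{ss:reduction}, we may assume that the nodes lie in $\bfI$. A chain of modifications at distinct nodes is determined by its two ends. The iterated fibre product of the Hecke correspondences therefore maps injectively to the fibre product of \ref{ss:quiver}. The dimension bound for the latter shows that it has the expected dimension. Hence $X$ is a sheaf, and has no negative self--extensions.

(2) We first show that $\End^0$ is one--dimensional for $\E_a$, $\E_a\F_c$, $\E_a\E_b$ and $\E_a\E_b\F_c$, where $a,b,c$ are distinct and $a\perp b$. Write such a word as $\E_aX\one_\mu\cong X\E_a\one_\mu$, and let $\nu$ be the target of $X\one_\mu$. Then $\nu_a-\mu_a\in\{0,1\}$. If $\nu_a\leq-1$, then (K1) and (K2) give
\[\End^0(\E_aX)\cong\End^{2\nu_a}(\F_aX)\oplus\textstyle\bigoplus_{0\leq p<-\nu_a}\End^{-2p}(X)\]
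which is $\End^0(X)$ by (1). Otherwise $m=\mu_a+2\geq1$, and adjunction on the other side gives
\[\End^0(X\E_a)\cong\End^{-2m}(X\F_a)\oplus\textstyle\bigoplus_{0\leq p<m}\End^{-2p}(X)\]
which is again $\End^0(X)$. We conclude by induction, since adjoint kernels have the same $\End^0$.

By adjunction and (K3), the first space in (2) is $\End^0(\E_i\F_j)$. For the second, note that $\hI$ contains no triangle. If $i\perp j$ the space is $\End^0(\E_i\E_j\F_k)$, and if $j\perp k$ it is $\End^0(\E_j\E_k\F_i)$. If $i\perp k$, moving both $\E_k$ and $\E_i$ across by adjunction identifies it with
\[\Hom^0(\F_k\E_j\F_i,\F_i\E_j\F_k)\cong\End^0(\E_i\E_k\F_j)\]
\end{pf}

For $i\neq j$, let $\tau:\E_i\E_j\to\E_j\E_i$ be a generator of the first space. With respect to either strand, it is the mate of an isomorphism (K3). If $i\perp j$, it is invertible by (K4).

\subsection{Dots}\label{ss:dots}
By (D1), there is an element $x_i\in\End^2(\E_i)$ such that
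\[\kappa_\zeta\E_i-\E_i\kappa_\zeta=\bar\alpha_i(\zeta)\,x_i\]
On $\E_i\E_j$ with $i\neq j$, each dot is a difference of classes $\kappa_\zeta$ in the two outer regions. Dots therefore slide through $\tau$.

Fix $\zeta$ with $\bar\alpha_i(\zeta)=1$, and let $\kappa_L,\kappa_M,\kappa_R$ be its classes in the three regions of $\E_i\E_i$. By (D2), we may identify $\END(\E_i^2)$ with the $2\times2$ matrices over $\END(\E_i^{(2)})$ in such a way that
\[\kappa_M=\begin{pmatrix}a&1\\c&d\end{pmatrix}.\qquad\text{Set}\qquad\tau=\begin{pmatrix}0&0\\1&0\end{pmatrix}\]
Then $\tau^2=0$ and $\tau\kappa_M\tau=\tau$. If $A=a+d-\kappa_L-\kappa_R$, then
\begin{equation}\label{eq:A}
\tau x_2-x_1\tau=x_2\tau-\tau x_1=1+A\tau,\qquad(x_1x_2)_{12}=-A
\end{equation}

We will use the following remark repeatedly. For a word $X$ and $g\in\END(X)$,
\begin{equation}\label{eq:nonzero}
\E_i^2X\neq0\quad\Longrightarrow\quad x_i-g\neq0\ \text{ on }\ \E_iX
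\end{equation}
Indeed, if $x_i=g$, then $\kappa_M=\kappa_R+g$ commutes with $\tau$ on $\E_i^2X$. Hence $\tau=\tau\kappa_M\tau=0$, and $\E_i^{(2)}X=0$.

\subsection{Two colours}\label{ss:two}
We now establish all the relations which involve at most two nodes.

\smallskip\noindent{\em The quadratic relation.} If $i\perp j$, we normalise the two crossings to be mutually inverse. Let $i\sim j$. By (D3), $x_i-x_j$ vanishes on the cone of $\tau$, so it factors through $\tau$. By Lemma \ref{ss:bounds}, it is a multiple of $\tau^2$, on $\E_i\E_j$ as well as on $\E_j\E_i$. Both multiples are non--zero by \eqref{eq:nonzero}. Computing $\tau^3$ in two ways shows that they are equal, provided that $\tau(x_i-x_j)\neq0$. This holds because the mate of that map is an isomorphism composed with $x_i-x_j\in\END(\E_i\F_j)$. We may thus rescale $\tau$ so that (H2) holds.

\smallskip\noindent{\em The braid relation on $\E_i\E_i\E_j$ and $\E_j\E_i\E_i$.} By taking mates, we must show that the isomorphism $\F_j\E_i^2\cong\E_i^2\F_j$ given by (K3) commutes with the crossing of $\E_i^2$. Choose $\zeta$ with $\bar\alpha_j(\zeta)=0$, so that it commutes with $\kappa_M$. Let $\tau'$ be the transport of $\tau$. By Lemma \ref{ss:bounds} (1), $\tau'=r\tau$ for some $r\in\End^0(\E_i^{(2)}\F_j)$. The relation $\tau'\kappa_M\tau'=\tau'$ gives $r^2=r$. Since $\tau'\kappa_M+\kappa_M\tau'$ is invertible, so is $r$. Hence $r=1$.

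\smallskip\noindent{\em The relation} (H1) {\em on $\E_i^2\one_\mu$.} Choose $j\sim i$. Moving the strand $j$ across $\E_i^2$ and back gives $(x_1-x_j)(x_2-x_j)$, which commutes with the crossing of $\E_i^2$ by the previous step. So do $x_j$ and $x_1+x_2=\kappa_L-\kappa_R$. By \eqref{eq:A}, it follows that $A\E_j=0$, and similarly $\E_jA=0$. If $\mu_j\geq1$, then $\one_\mu$ is a summand of a shift of $\E_j\F_j\one_\mu$. Otherwise, $\one_{\mu+2\bar\alpha_i}$ is a summand of a shift of $\F_j\E_j\one_{\mu+2\bar\alpha_i}$. In either case $A=0$.

\smallskip\noindent{\em The braid relation on $\E_i^3$.} By (H1), $\sigma=\tau_1\tau_2\tau_1-\tau_2\tau_1\tau_2$ satisfies $\sigma x_1=x_3\sigma$. Moreover $\sigma\tau_1=0$, because $\END(\E_i^3)$ vanishes in degrees less than $-6$. Thus
\[\sigma=\sigma(\tau_1x_2-x_1\tau_1)=-x_3\sigma\tau_1=0\]

\smallskip\noindent{\em The braid relation on $\E_i\E_j\E_i$.} If $i\perp j$, it follows from that on $\E_i\E_i\E_j$. Let $i\sim j$. The relations proved so far show that $e=\epsilon\tau_1\tau_2\tau_1$ and $e'=-\epsilon\tau_2\tau_1\tau_2$ are orthogonal idempotents. Moving the last crossing of $e$ to the front gives a rank one idempotent in the matrix algebra $\END(\E_j\E_i^2)$. The image of $e$ is therefore a shift of $\E_j\E_i^{(2)}$. Similarly, that of $e'$ is a shift of $\E_i^{(2)}\E_j$. Counting indecomposable summands in (K4) gives $e+e'=1$.

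\subsection{Three colours}\label{ss:three}
Regard the affine weights as the vertices of the standard cubical decomposition of $\mathbb R^{\hI}$. On each square, we are still free to multiply one crossing by a scalar and the other by its inverse. This freedom is a $\C^\times$--valued $2$--cochain.

Let $i,j,k$ be distinct. On $\E_i\E_j\E_k$, we have
\begin{equation}\label{eq:nonvanish}
(\tau_1\tau_2\tau_1)\tau_1=\tau_1\tau_2Q_{ij},\qquad(\tau_2\tau_1\tau_2)\tau_2=\tau_2\tau_1Q_{jk}
\end{equation}
Up to isomorphisms, the mates of the right--hand sides are $Q_{ij}$ on $\E_i\E_j\F_k$ and $Q_{jk}$ on $\E_j\E_k\F_i$. They are non--zero by \eqref{eq:nonzero}. Thus both triple crossings are non--zero, for every ordering of the colours. By Lemma \ref{ss:bounds},
\[\tau_1\tau_2\tau_1=c_{ijk}\,\tau_2\tau_1\tau_2,\qquad c_{ijk}\in\C^\times\]
Substituting this twice in each identity of \eqref{eq:nonvanish} gives $c_{jik}c_{ijk}=1=c_{ikj}c_{ijk}$. Hence $c$ is a cubical $3$--cochain. Rescaling the crossings multiplies it by a coboundary.

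We claim that $c$ is a cocycle. Any four nodes of $\hI$ can be divided into two sets $J,J'$ of pairwise orthogonal nodes. Let $\E_J,\E_{J'},\F_{J'}$ be the corresponding products. Up to isomorphisms, the longest crossing on $\E_J\E_{J'}$ is the mate of $\F_{J'}\E_J\cong\E_J\F_{J'}$, and is therefore non--zero. Now go around the Zamolodchikov cycle of reduced expressions of the longest element of $\mathfrak S_4$. It uses one braid move for each of the eight facets of the $4$--cube, and multiplies the longest crossing by the value of $dc$ on this cube. Thus $dc=1$.

Let $\wt\Omega\subset\mathbb R^{\hI}$ be the preimage of $\Omega$. The cocycle $c$ is defined on the union of the cubes which meet $\wt\Omega$. Since $\wt\Omega$ is convex, the restriction of $c$ to the cubes contained in $\wt\Omega$ is a coboundary. After rescaling, $c=1$ there. This proves Proposition \ref{ss:KLR}.\qed

\section{Proof of Theorem \ref{ss:main} I}\label{se:descent}

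In this section we prove part (1). Fix a ball $\Omega$ which contains all weights within three simple roots of $\hI$ of a weight of $V_\lambda$. Fix $N$ as in Proposition \ref{ss:KLR}, and denote objects attached to $\bw'$ by a prime.

\subsection{Adding a projective module}\label{ss:x}
The indecomposable projective module over the preprojective algebra with head at $k$ has its socle at the dual node $k^*$. Its dimension vector, viewed in the root lattice, is $\varpi_k+\varpi_{k^*}$. Frame it by two lines. The first is mapped by $\imath$ to the generator, and $\jmath$ projects the socle onto the second. Then $\imath\jmath=0$, so the moment map equation holds.

Let $\xi\in\M(\bv^0,\bw^0)$ be the sum of $N$ copies of each of these framed modules. Then $\bw'=\bw+\bw^0$. The complexes $C_k$ are exact at $\xi$, since they have rank $0$, $\sigma_k$ is injective and $\varrho_k$ is surjective.

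Grade $\xi$ so that $B,\imath,\jmath$ have degree one. Shift each summand so that the parity of the degree on $V_l^0$ is the colour of $l$ in a bipartition of $\bfI$. The grading of $W^0$ defines an embedding $G\to G'$ whose image fixes $\xi$. By our choice of parities, $-1\in\C^\times\subset G$ acts trivially on $\M(\bv^0,\bw^0)$.

Let $Z_\bw\subset G_\bw$ be the subgroup of scalars. The product $\M_\mu\times\M(\bv^0,\bw^0)$ is a component of its fixed locus in $\M'_\mu$. This has two consequences. First, $y\mapsto y\oplus\xi$ is a $G$--equivariant closed embedding $\iota:\M_\mu\to\M'_\mu$, whose codimension does not depend on $\mu$. Second, the tangent space $T$ of $\M'_\lambda$ at $\xi$ has the following property:
\begin{equation}\label{eq:even}
\text{the $Z_\bw$--invariant part of $T$ has only even $\C^\times$--weights.}
\end{equation}

\subsection{}\label{ss:iota}
\begin{lem}
There is a linear function $\ell$ such that $\mathsf I=q^{\ell(\bv)}\iota_*$ satisfies $\E_i'\mathsf I\cong\mathsf I\E_i$ and $\F_i'\mathsf I\cong\mathsf I\F_i$ for all $i\in\hI$.
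\end{lem}
\begin{pf}
Let $i\in\bfI$. Over either of its two ends, $\fP_i^{(r)}$ represents a functor of subspaces, or of quotients, which depends only on the quasi--isomorphism class of $C_i$. Since $C_i$ is exact at $\xi$, the base change of $\fP_i'^{(r)}$ along $\iota$, on either side, is $\fP_i^{(r)}$. It has the expected dimension, so the base change is Tor--independent. By \ref{ss:Hecke}, $\F_i'^{(r)}$ restricts to $q^{rc_i}\F_i^{(r)}$ for a constant $c_i$, which we absorb in $\ell$. The same statement follows for the adjoints $\E_i'^{(r)}$, because relative dualising sheaves commute with this base change.

It follows that $\Theta_i'\mathsf I$ is an iterated extension of twists of the sheaves $\mathsf IA_s$. By (R2), the ideal of $\iota$ acts on it by zero, since it would otherwise give a non--zero map between pure sheaves with distinct supports. Thus $\Theta_i'\mathsf I\cong\mathsf I\Theta$, where $\Theta$ is the twisted convolution of a complex with the same terms as the Rickard complex. Since $\Theta_i'$ is invertible, $\Theta$ is indecomposable. By (R1), no differential between non--zero terms of this complex vanishes, and $\Theta\cong\Theta_i$.

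Finally, $\Y_k'$ restricts to $\Y_k$ times a constant character. The case $i=0$ now follows from the definition of $\E_0$ and $\F_0$.
\end{pf}

\subsection{Descent}\label{ss:descent}
Let $\PP'$ be the full subcategory of the $G$--equivariant derived category of $\bigsqcup\M_\mu'$ on the objects $\mathsf IM$, $M\in\PP$. It is stable under all words. Let $\N$ consist of the morphisms $g$ of $\PP'$ such that $X'(g)$ is zero on cohomology sheaves for every word $X$ whose target has finite weight $\lambda$. This is an ideal, and it is stable under all words.

\begin{prop}
The functor $\mathsf I:\PP\to\PP'/\N$ is an equivalence.
\end{prop}
\begin{pf}
Its kernel is a stable ideal which does not contain the identity of $\OO$. It is therefore faithful by Proposition \ref{ss:pure} (4), and it suffices to compare the dimensions of Hom spaces. By adjunction on both sides, we are reduced to morphisms from $\mathsf I\OO=\OO_\xi$ to $\OO_\xi\otimes V\sh n$, with $V$ as in Proposition \ref{ss:pure} (1). We must show that these lie in $\N$ when $n>0$.

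Since $\Ext^*(\OO_\xi,\OO_\xi)=\bigwedge^*T$, such a morphism factors through the universal extension class $t:\OO_\xi\to\OO_\xi\otimes T^*[1]$. For a word $X$ of weight $d\delta$, the morphism $X'(t)$ induces $G$--equivariant maps
\[H^m(X\OO)\longrightarrow H^{m+1}(X\OO)\otimes T^*\]
By Proposition \ref{ss:pure} (1), $Z_\bw$ acts on $H^m(X\OO)$ with weight $d$, and $\C^\times$ acts with weight $m+(h-1)d$. These maps therefore vanish by \eqref{eq:even}.
\end{pf}

The morphisms of Proposition \ref{ss:KLR} act on $\PP'$, hence on $\PP'/\N\simeq\PP$. Consider the $2$--category of the functors on $\PP$ given by sums of shifts of words and their summands, with the natural transformations induced by $G'$--equivariant morphisms of kernels. It satisfies the hypotheses of (U3). This proves Theorem \ref{ss:main} (1).

\section{Proof of Theorem \ref{ss:main} II}\label{se:end}

\subsection{Proof of Theorem \ref{ss:main}, (3)}\label{ss:basis}
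Let $b$ be a global basis element of $V(\lambda)$. By (E4) and (U2), there is a $1$--morphism $X_b$ of $\U\one_\lambda$ whose class maps $u_\lambda$ to $b$. For $b=u_\lambda$, we take $X_b=\one_\lambda$. Set $M_b=X_b\OO$, so that $[M_b]=f(b)$ in $\Lambda$.

By Proposition \ref{ss:pure} (3) and (E3),
\begin{equation}\label{eq:orthonormal}
\langle M_b,M_{b'}\rangle=(b,b')\in\delta_{bb'}+v\Z[v]
\end{equation}
The $M_b$ are therefore indecomposable, and pairwise non--isomorphic up to shift. Their classes span the image of $f$, which contains the class of every $X\OO$. Hence every indecomposable object of $\PP$ is a shift of some $M_b$.

By Proposition \ref{ss:pure} (2), $\Hom(M_b,q^mM_{b'}[n])$ vanishes unless $m=-n$. By \eqref{eq:orthonormal}, it vanishes for $n<0$, and for $n=0$ unless $b=b'$, in which case it is $\C$. The objects $q^mM_b$ generate $\D$ by Proposition \ref{ss:gen}. Their extension closure is thus the heart of a bounded $t$--structure, of which they are the simple objects.\qed

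\subsection{Proof of Theorem \ref{ss:main}, (2)}
Evaluation on $\OO$ is a functor $\mathrm{ev}:\U\one_\lambda\to\PP$. It is essentially surjective by \ref{ss:basis}. We claim that it is full. By adjunction, it suffices to show that
\[\HOM(\one_\lambda,X)\longrightarrow\HOM(\OO,X\OO)\]
is onto for every word $X$ of weight zero.

Let $\mathcal I$ be the ideal generated by the $1$--morphisms which factor through a weight whose finite part is not a weight of $V_\lambda$. It is killed by $\mathrm{ev}$. By (U1) and (E1), the class of $\one_\lambda$ generates a quotient of $V(\lambda)$ in the split Grothendieck group of $\U\one_\lambda/\mathcal I$. Write $X\OO\cong\bigoplus_pM_{b_p}\sh{n_p}$. Since $f$ is injective, $Xu_\lambda=\sum_pv^{-n_p}b_p$. By the Krull--Schmidt property, it follows that
\[X\cong\textstyle\bigoplus_pX_{b_p}\sh{n_p}\quad\text{modulo }\mathcal I\]
By Proposition \ref{ss:pure} (1), $\HOM(\OO,X\OO)$ is spanned by the inclusions of the summands with $b_p=u_\lambda$. These come from $\U$, which proves the claim.

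The kernel of $\mathrm{ev}$ is a proper stable ideal. It is maximal by Proposition \ref{ss:pure} (4). Hence $\mathrm{ev}$ induces an equivalence $\VV(\lambda)\to\PP$, and Proposition \ref{ss:gen} gives $K^b(\VV(\lambda))\simeq\D$.\qed

\end{document}
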